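\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{quant}{Theorem~6.1}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\emp}{\mathrm{emp}}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\expect}{\mathbf{E}}

\begin{document}
\title{Rounded expanding maps of the circle and Lanford's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

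\begin{abstract}
Let $f$ be an expanding map of the circle, let $X$ be a set of $N$ points, and let $f_X\colon X\to X$ be obtained by applying $f$ and rounding to $X$. Lanford conjectured that, for typical $f$ and equally spaced $X$, the $k$-th image of the uniform distribution under $f_X$ approaches the absolutely continuous invariant measure of $f$ when $\ln N\ll k\ll\sqrt N$. We prove this convergence for almost every $C^r$ map in the sense of prevalence, where $1<r\le\infty$, as $N$ runs through a set of density one containing all large powers of $2$. There is no restriction on how fast $k$ tends to infinity. Moreover, all but $N^{o(1)}$ points of $X$ fall into periodic orbits which are close in distribution to the invariant measure. The same results hold when $X$ is a random sample of the circle. The proof combines a union bound over short orbit segments with a comparison between iterated preimages and a critical branching process.
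\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Rounded circle maps.}
A \emph{grid} is a finite set $X\subseteq S^1=\RR/\ZZ$ together with a partition of $S^1$ into half-open arcs $I_x\ni x$, one for each $x\in X$, called \emph{cells}. The rounding map $\pi\colon S^1\to X$ sends $I_x$ to $x$. Any $f\colon S^1\to S^1$ then gives a finite dynamical system
\[ f_X=\pi\circ f\colon X\to X. \]
We call a grid of size $N$ \emph{admissible} if every cell has length at most $(\ln N)^2/N$ and every arc of length $1/N$ contains at most $(\ln N)^2$ points of $X$. One example is the \emph{regular} grid $\frac1N\ZZ/\ZZ$ with cells of equal length, which models fixed-precision arithmetic. Another is a sample of $N$ independent uniform points, with each cell running from one sample point to the next. Almost surely these samples are admissible for all large $N$.

When $X$ is such a sample and $f$ is a rotation, $f_X$ is the random cyclic dynamical system of Adamaszek, Adams and Motta \cite{AAM}. They found that rounding changes the dynamics substantially. For instance, under the rotation by $p/q$ only about $N/q$ points remain periodic. Here we ask what survives rounding when $f$ is chaotic.

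By an \emph{expanding map} we mean a map $f\colon S^1\to S^1$ with H\"older continuous derivative $f'>1$. It has a unique absolutely continuous invariant probability measure $\mu_f$, which describes the statistics of Lebesgue almost every orbit. The corresponding objects for $f_X$ are
\[ \nu_k=(f_X^k)_*\pi_*\Leb\qquad\text{and}\qquad \emp_k(x)=\frac1k\sum_{t=0}^{k-1}[f_X^t(x)], \]
where $[z]$ is the unit mass at $z$. For the regular grid, $\nu_0$ is the uniform distribution on $X$. These measures need not resemble $\mu_f$: for $f(x)=2x$ on the regular grid of size $2^n$, every orbit reaches $0$ in $n$ steps.

\subsection*{Rounded expanding maps --- main results.}
We show that such failures are exceptional. Below, $W$ is the Wasserstein distance, which metrizes weak convergence. ``Almost every'' is meant in the sense of prevalence \cite{HSY}, the standard substitute for full Lebesgue measure in a function space; the definition is recalled in Section~\ref{sec:lanford}.

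\begin{main}
Let $1<r\le\infty$, and let $X_N$ be grids of size $N$, admissible for all large $N$. For almost every $C^r$ expanding map $f$ there are constants $C,c>0$ and $\theta<1$, and a set $\cN\subseteq\NN$ of density one containing all large powers of each integer $a\ge2$, such that the following hold for $X=X_N$ with $N\in\cN$.
\begin{itemize}
\item For every $k\ge0$ we have $W(\nu_k,\mu_f)\le C\theta^k+C(\ln N)^{-1/4}$.
\item All but at most $\exp(5(\ln N)^{2/3})$ points $x\in X$ satisfy
\[ W\big(\emp_k(f_X^t(x)),\mu_f\big)\le C(\ln N)^{-1/4}\qquad\text{for all }t\ge0\text{ and }k\ge(\ln N)^5. \]
In particular, this bound holds for the uniform measure on the periodic orbit reached by $x$.
\item The fraction of periodic points of $f_X$ is at most $\exp(-c(\ln N)^{2/3})$.
\end{itemize}
\end{main}

The main theorem follows from a statement about one grid and an explicit random map. Fix a smooth $\psi\colon\RR\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. For $j\ge3$ and $i\in\ZZ/2^j\ZZ$, regard $\psi_{j,i}(x)=\psi(2^jx-i)$ as a function on $S^1$. Given a map $f_0$ and an integer $J\ge3$, put
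\begin{equation}\label{eq:series}
f=f_0+\sum_{j\ge J}\frac1{j!}\sum_i\xi_{j,i}\psi_{j,i},
\end{equation}
where the coefficients $\xi_{j,i}$ are independent and uniform on $[0,1]$. The series converges in $C^\infty$.

\begin{quant}
Let $f_0$ be an expanding map, and let $J$ be so large that every realization of \eqref{eq:series} is expanding. There are $C,c>0$ and $\theta<1$ such that, for every admissible grid of sufficiently large size $N$, the three conclusions of the Main Theorem hold with probability at least $1-\exp(-c(\ln N)^{2/3})$.
\end{quant}

The difficulty is that a $C^\infty$ perturbation makes only $N^{o(1)}$ rounding errors independent, whereas orbits are expected to run for about $\sqrt N$ steps before closing. We therefore never follow an orbit for long. In Section~\ref{sec:forward} we show that \emph{every} orbit segment of length about $(\ln N)^4$ is well distributed, unless it starts at one of $N^{o(1)}$ \emph{trapped} points. In Section~\ref{sec:backward} we use a finer scale of \eqref{eq:series} to show that only $N^{o(1)}$ orbits ever meet a trapped point. In Section~\ref{sec:fixed} we remove the averaging over time. The distance $\|\nu_k-\nu_{k+1}\|_1$ is small at one time $k=N^{o(1)}$, and it cannot increase afterwards.

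\subsection*{Related models.}
The proofs in \cite{AAM} follow the arcs $f_X^{-k}(y)$ backwards in time in order to find the \emph{level} of $y$, that is, the largest $k$ for which this set is nonempty. For an irrational rotation the lengths of these arcs behave like a random walk with mean zero. We follow the same arcs, which for an expanding map also branch. For the regular grid and a bounded number of steps, a description of preimages by random trees goes back to Flockermann \cite{Fl} and Guih\'eneuf \cite{G2}. The latter deduced that generically the fraction of periodic points tends to $0$. We need such a description to a growing depth, and at points selected by their forward orbits. For further work on the rotation model see \cite{Pa}, and for a related lattice model see \cite{HK}.

If rounding is replaced by small absolutely continuous noise, drawn afresh at every step, then convergence to $\mu_f$ is the classical stochastic stability of expanding maps \cite{Ki}. That model omits the two features which matter here: orbits of $f_X$ merge, and they all become periodic. These features are usually modelled by treating $f_X$ as a random mapping \cite{GOY,La}, which is a heuristic.

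\subsection*{Application and motivation: Lanford's conjecture.}
A computed orbit of an expanding map separates from the true orbit after about $\ln N$ steps. It is shadowed by some other true orbit, but nothing forces that orbit to be typical for $\mu_f$. Lanford \cite{La} asked why simulations nevertheless give the correct statistics. He proposed that, for typical $f$ and the regular grid, $\nu_k\to\mu_f$ when $\ln N\ll k\ll\sqrt N$; see \cite{GM} for a discussion of this conjecture.

Guih\'eneuf and Monge \cite{GM} determined the asymptotic distance from $\nu_k$ to $f^k_*\Leb$ for generic $f$ and fixed $k$. G\'ora and Boyarsky \cite{GB} obtained the correct statistics under the assumption that $f_X$ has orbits of length proportional to $N$. In the opposite direction, for Baire generic conservative $C^1$ diffeomorphisms of tori, the periodic orbits of the rounded maps accumulate on all invariant measures \cite{G1}. To our knowledge, convergence in Lanford's range had not been proved for any natural notion of a typical smooth map. Corollary~\ref{cor:lanford} proves it for almost every map, outside a set of $N$ of density zero, and without either restriction on $k$.

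\section{Preliminaries on expanding maps and grids}

\subsection{Definitions and basic facts}
Fix an integer $d\ge2$ and numbers $1<\lambda<\Lambda$ and $0<\alpha<1$. Let $\cE$ be the class of circle maps of degree $d$ with
\[ \lambda\le f'\le\Lambda\qquad\text{and}\qquad |f'(x)-f'(y)|\le\Lambda|x-y|^\alpha. \]
We use the same symbol for a map and its lift to $\RR$, and write $|x-y|$ for distance on $S^1$. Constants $C,c>0$, and those implied by $O(\cdot)$, depend only on $\cE$ and $\psi$, and may change from line to line.

The transfer operator of $f\in\cE$ is $\cL\phi(z)=\sum_{f(z')=z}\phi(z')/f'(z')$. We use the following classical facts \cite[Chapter 2]{Ba}, \cite[Chapter 2]{Vi}. The density $\rho$ of $\mu_f$ satisfies $\cL\rho=\rho$, and
\begin{equation}\label{eq:gap}
\rho\ge c,\qquad\|\rho\|_\alpha\le C,\qquad \Big\|\cL^k\phi-\rho\int\phi\Big\|_\alpha\le C\theta^k\|\phi\|_\alpha .
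\end{equation}
Here $\|\cdot\|_\alpha$ is the H\"older norm, and $c$, $C$ and $\theta<1$ are uniform over $\cE$. In particular the density $\cL^k1$ of $f^k_*\Leb$ is at least $c$ and has H\"older norm at most $C$.

For probability measures on $S^1$, the distance $W(\mu,\mu')$ is the supremum of $\int\phi\,d(\mu-\mu')$ over $1$-Lipschitz functions $\phi$. It is convex in each argument, and it is at most $1$ and at most the total variation norm $\|\mu-\mu'\|_1$. A $1$-Lipschitz function has $\sum n^2|\hat\phi(n)|^2\le1$, so
\begin{equation}\label{eq:fourier}
W(\mu,\mu')^2\le\sum_{n\ne0}n^{-2}|\hat\mu(n)-\hat\mu'(n)|^2 .
\end{equation}

\begin{lemma}\label{lem:basic}
For $f,F\in\cE$ and $k\ge1$ we have
\[ W(\mu_f,\mu_F)\le C\theta^k+C\Lambda^k\|f-F\|_\infty,\qquad \int_{S^1} W\Big(\frac1k\sum_{s<k}[F^s(z)],\mu_F\Big)dz\le\frac C{\sqrt k}. \]
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:gap} by comparing $f^k_*\Leb$ with $F^k_*\Leb$. For the second, \eqref{eq:gap} shows that under $\mu_F$ the covariance of $e^{2\pi inz}$ and $e^{2\pi inF^s(z)}$ is $O(\theta^s|n|^\alpha)$. Hence the $n$-th Fourier coefficient of the empirical measure has variance $O(|n|^\alpha/k)$. Now use \eqref{eq:fourier}, $\alpha<1$ and $\Leb\le C\mu_F$.
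\end{proof}

\subsection{The random map at one scale}
Until Section~\ref{sec:lanford}, $f$ is given by \eqref{eq:series}, every realization of $f$ lies in $\cE$, and $X$ is an admissible grid of sufficiently large size $N$. We put
\[ b=\ln N,\qquad\delta=\frac{b^2}N,\qquad T=\Big\lceil\frac{3b}{\ln\lambda}\Big\rceil,\qquad K=\lceil b^4\rceil,\qquad H=\lceil\exp(b^{2/3})\rceil . \]
Rounding moves a point by at most $\delta$, and an arc of length $O(\delta)$ contains $O(b^4)$ points of $X$.

We use the randomness at only two scales,
\[ j_1=\lceil b^{1/2}\rceil\qquad\text{and}\qquad j_2=\lceil b^{9/10}\rceil. \]
To \emph{work at scale} $j\in\{j_1,j_2\}$ means to condition on the coefficients of all other scales, to drop the index $j$, and to write
\[ f=F+\sigma\sum_i\xi_i\psi_i,\qquad\sigma=\frac1{j!},\qquad\ell=2^{-j},\qquad m=\Big\lfloor\frac j{10\log_2\Lambda}\Big\rfloor . \]
The map $F\in\cE$ is then deterministic, and $\cL$ and $\rho$ refer to $F$. At both scales $\sigma=N^{-o(1)}$, while $\sigma$ is smaller than any fixed power of $\ell$. Moreover
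\begin{equation}\label{eq:scale}
0\le f-F\le4\sigma,\qquad|f'-F'|\le C\sigma/\ell,\qquad\Lambda^m\le\ell^{-1/10},\qquad W(\mu_f,\mu_F)\le1/b,
\end{equation}
where the last bound is Lemma~\ref{lem:basic} with $k=j$.

\subsection{Separation of orbits}
The next lemma says that a rough record of every $m$-th point of an orbit determines its starting point up to a few cells.

\begin{lemma}\label{lem:separation}
There is $c_0>0$ with the following property. Let $g\le\tilde g$ be lifts of maps in $\cE$, and let $x_k,\tilde x_k$, for $0\le k<T$, be real numbers with $|x_{k+1}-g(x_k)|\le\delta$ and $|\tilde x_{k+1}-\tilde g(\tilde x_k)|\le\delta$. Let $1\le m\le T/2$, and let $\gamma\ge\|\tilde g-g\|_\infty+\delta$ satisfy $\Lambda^m\gamma\le c_0$. If $|\tilde x_0-x_0|\le\gamma$, and $\tilde x_k-x_k$ is within $\gamma$ of an integer for every multiple $k<T$ of $m$, then $\tilde x_0-x_0\le C\delta$.
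\end{lemma}
\begin{proof}
Put $\Delta_k=\tilde x_k-x_k$ and $\kappa=2\delta/(\lambda-1)$, and suppose $\Delta_0>\kappa+\delta$. Whenever $\Delta_k\ge0$ we have
\[ \lambda\Delta_k-2\delta\le\Delta_{k+1}\le\Lambda\Delta_k+2\gamma. \]
The left inequality gives $\Delta_k-\kappa\ge\lambda^k\delta$ for all $k$, so $\Delta_k>1$ for $k\ge T/2$. By the right inequality, $\Delta_k\le\gamma$ implies $\Delta_{k+m}\le C\Lambda^m\gamma<\frac12$. By induction $\Delta_k\le\gamma$ for every multiple $k<T$ of $m$. The last such multiple is at least $T/2$, a contradiction.
\end{proof}

\section{Classifying and counting trapped points}\label{sec:forward}

In this section we work at scale $j=j_1$. For $x\in X$ we write $x_t=f_X^t(x)$.

\subsection{Fresh times}

\begin{definition}
A time $t\ge0$ is \emph{fresh} for $x$ if $|x_t-x_s|>3\cdot2^{-j_1}$ for all $0\le s<t$. The point $x$ is \emph{$k$-trapped} if there is $0\le t<k$ such that no time in $(t,t+T]$ is fresh for $x$.
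\end{definition}

For example, a point of period at most $k$ is $k$-trapped. If $x_s$ is $k$-trapped, then $x$ is $(k+s)$-trapped.

At a fresh time the orbit meets a coefficient which has not yet influenced it. Indeed, fix values $x_0,\dots,x_t$ for which $t$ is fresh, and choose $i$ with $|x_t-i\ell|\le\ell/2$. Then $\psi_i(x_s)=0$ for $s<t$, so the event that the orbit begins with these values does not involve $\xi_i$. Conditionally on this event and on all other coefficients,
\begin{equation}\label{eq:kick}
f=f_u=G+\sigma u\psi_i,\qquad\psi_i(x_t)=1,\qquad u\text{ is uniform on }[0,1],
\end{equation}
where $G$ is fixed. The map amplifies this randomness to macroscopic size within $\tau=\lceil b^{2/3}\rceil$ steps. To prove this we compare derivatives in the parameter and in space, a standard device in one-dimensional dynamics \cite{BC}.

\begin{lemma}\label{lem:kick}
Condition on $x_0,\dots,x_t$, and suppose $t$ is fresh. Let $\tau\le k\le2\tau$. Then $t+k$ fails to be fresh with probability at most $C(t+k)\ell$, and every Lipschitz function $h\ge0$ satisfies
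\[ \expect[h(x_{t+k})]\le C\int h+N^{-1/2}\,\mathrm{Lip}(h). \]
\end{lemma}
\begin{proof}
Condition as in \eqref{eq:kick}, and let $y_s(u)=f_u^s(x_t)\in\RR$. For $s\le2\tau$, the point $x_{t+s}$ is within $C\Lambda^{2\tau}\delta\le N^{-1/2}$ of $y_s(u)$ modulo $1$. Both assertions therefore follow once we show that, for $0\le k'<k$, the law of $\Phi(u)=y_k(u)-y_{k'}(u)$ modulo $1$ has density at most $C$.

The derivatives $v_s=\partial_uy_s$ satisfy $v_0=0$, $v_1=\sigma$ and $v_{s+1}=f_u'(y_s)v_s+\sigma\psi_i(y_s)$. Since $0\le\psi_i\le1$, we get
\[ v_{s+1}\ge\lambda v_s,\qquad(1-\lambda^{-1})v_k\le\Phi'\le v_k,\qquad1\le\frac{v_k}{\sigma\prod_{s=1}^{k-1}f_u'(y_s)}\le\frac\lambda{\lambda-1}. \]
Suppose the real numbers $\Phi(u)$ and $\Phi(u')$ differ by at most $2$. Then $y_s(u)$ and $y_s(u')$ differ by at most $C\lambda^{s-k}$, and so
\[ \sum_{s=1}^{k-1}\big|f_u'(y_s(u))-f_{u'}'(y_s(u'))\big|\le C\sum_{s<k}\lambda^{\alpha(s-k)}+C\tau\sigma/\ell\le C. \]
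Hence $\Phi'(u)\le C\Phi'(u')$. Also $\Phi'\ge c\sigma\lambda^\tau\ge1$, because $\ln(1/\sigma)=O(\sqrt b\ln b)$. We can thus cut $[0,1]$ into intervals whose images under $\Phi$ have length between $1$ and $2$. Conditionally on $u$ lying in any one of them, $\Phi(u)$ modulo $1$ has density at most $C$.
\end{proof}

\subsection{Equidistribution away from trapped points}

\begin{proposition}\label{prop:equi}
With probability at least $1-1/N$, every $x\in X$ which is not $K$-trapped satisfies $W(\emp_K(x),\mu_f)\le Cb^{-1/4}$.
\end{proposition}
\begin{proof}
Fix $x\in X$. Call a time $t<K$ \emph{unlucky} if it is fresh and some time in $[t+\tau,t+2\tau]$ is not. This event is determined by $x_0,\dots,x_{t+2\tau}$. Given $x_0,\dots,x_t$, it has probability at most $p=C\tau K\ell$ by Lemma~\ref{lem:kick}, and $Kp\le1/e$. A given residue class modulo $2\tau$ therefore contains $3b$ or more unlucky times with probability at most $(Kp)^{3b}\le N^{-3}$. So, except with probability $2\tau N^{-3}$,
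\begin{equation}\label{eq:unlucky}
\text{there are at most $b^2$ unlucky times.}
\end{equation}

Next let $h(z)=W\big(\frac1j\sum_{s<j}[F^s(z)],\mu_F\big)$. This function takes values in $[0,1]$, is $\Lambda^j$-Lipschitz, and has integral at most $Cb^{-1/4}$ by Lemma~\ref{lem:basic}. Let $V_t=h(x_{t+\tau})$ if $t$ is fresh, and $V_t=0$ otherwise. Lemma~\ref{lem:kick} gives $\expect[V_t\mid x_0,\dots,x_t]\le Cb^{-1/4}$. Each residue class modulo $\tau$ contains at least $b^3$ times below $K$. Azuma's inequality in each class shows that, except with probability $\tau N^{-3}$,
\begin{equation}\label{eq:azuma}
\sum_{t<K}V_t\le CKb^{-1/4}.
\end{equation}
With probability at least $1-1/N$, both \eqref{eq:unlucky} and \eqref{eq:azuma} hold for all $x\in X$. Assume this, and let $x$ not be $K$-trapped.

Suppose $T+\tau\le s<K$ and $s$ is not fresh. Let $t$ be the last fresh time with $t\le s-\tau$. As $x$ is not $K$-trapped, $t>s-\tau-T$. We claim that $t$ is unlucky. Otherwise $t+\tau$ is fresh, so $t+\tau>s-\tau$ by the choice of $t$. Then $s\in[t+\tau,t+2\tau]$, and $s$ would be fresh. This proves the claim, and by \eqref{eq:unlucky} only $O(b^3)$ times below $K$ are not fresh. Together with \eqref{eq:azuma} this gives
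\[ \frac1K\sum_{t<K}h(x_{t+\tau})\le Cb^{-1/4}. \]
During $j$ steps, the orbits of a point under $F$ and $f_X$ stay within $C\Lambda^j\sigma\le1/b$ of each other. Moreover $\emp_K(x)$ differs from $\frac1K\sum_{t<K}\emp_j(x_{t+\tau})$ by $O(\tau/K)$ in total variation. The result follows from the convexity of $W$ and \eqref{eq:scale}.
\end{proof}

\subsection{Expected number of trapped points}

\begin{proposition}\label{prop:trapped}
For $k\ge b$, the expected number of $k$-trapped points is at most $k^{C\sqrt b}$.
\end{proposition}
\begin{proof}
If $x$ is $k$-trapped, then the least $t$ for which $(t,t+T]$ contains no fresh time is itself fresh. So fix $x$ and $t<k$, suppose $t$ is fresh, and condition as in \eqref{eq:kick}. Let $U$ be the set of $u$ for which $(t,t+T]$ contains no fresh time.

For $u\in U$, each of $x_{t+1},\dots,x_{t+T}$ is within $3\ell$ of an earlier point of the orbit, and hence within $3T\ell$ of the fixed set $\{x_0,\dots,x_t\}$. Assign to $u$ a code which lists, for each multiple $n<T$ of $m$, an element of this set within $3T\ell$ of $x_{t+1+n}$. There are at most $k^{T/m+1}$ codes.

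Suppose $u<u'$ have the same code. Lift the two orbits from time $t$ on. Their values at time $t+1$ differ by $\sigma(u'-u)$, up to an error $2\delta$. Apply Lemma~\ref{lem:separation} from that time on, with $g=f_u$, $\tilde g=f_{u'}$ and $\gamma=6T\ell$. It gives $\sigma(u'-u)\le C\delta$. Thus $U$ has measure at most $Ck^{T/m+1}\delta/\sigma$.

Summing over $x$ and $t$ bounds the expectation by $Cb^2k^{T/m+2}/\sigma$. Finally $T/m=O(\sqrt b)$ and $1/\sigma=b^{O(\sqrt b)}$.
\end{proof}

\section{Levels, basins and branching processes}\label{sec:backward}

There are few trapped points, but a single one could still attract most of $X$. To exclude this we study the \emph{basin} $\bigcup_{k\ge0}f_X^{-k}(y)$ of a point $y$. In this section, the next one and the appendix we work at scale $j=j_2$. Both $\ell$ and $\lambda^{-m}$ are now smaller than any fixed power of $1/H$.

\subsection{The tree of preimages}
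Let $A=5\lambda/(\lambda-1)$. A \emph{node} is a pair $(z,I)$, where $z\in S^1$ and $I$ is a nonempty arc which is a union of cells, has length $|I|\le A\delta$, and lies within $A\sigma$ of $z$. We call $z$ the \emph{position} of the node and $w=|I|/\delta\le A$ its \emph{weight}.

For $x\in X$ we have $f_X(x)\in I$ exactly when $f(x)\in I$. The set $f^{-1}(I)$ consists of $d$ arcs of length at most $|I|/\lambda$, one within $(A+4)\sigma/\lambda$ of each $z'\in F^{-1}(z)$. Let $I'$ be the union of the cells of the grid points in the arc near $z'$. If $I'$ is nonempty, then $(z',I')$ is a node by the choice of $A$, and we call it a \emph{child} of $(z,I)$. The arc $I'$ depends only on the coefficients $\xi_i$ with $|i\ell-z'|\le3\ell$. In particular, different $z'\in F^{-1}(z)$ use disjoint sets of coefficients.

Starting from $(y,I_y)$ and taking children repeatedly gives the \emph{true tree} of $y\in X$. The arcs in its generation $k$ are disjoint, and the grid points in them form the set $f_X^{-k}(y)$. So the height of the tree is the level of $y$. If $Z_k(y)$ is the total weight of generation $k$, then
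\begin{equation}\label{eq:mass}
\nu_k(y)=\delta Z_k(y).
\end{equation}

The \emph{independent tree} is defined in the same way, from any root, except that each node uses its own independent copy of the coefficients $(\xi_i)$ to produce its children. It is a multitype branching process. We write $\tilde Z_k$ for the total weight of its generation $k$.

\subsection{The independent tree is critical}

\begin{lemma}\label{lem:onestep}
Let $(z,I)$ be a node of weight $w$ in the independent tree, and let $z'\in F^{-1}(z)$. Let $w'=|I'|/\delta\ge0$, and let $n'$ be the number of grid points in $I'$. Then
\[ \expect[w']=(1+O(\ell))\frac w{F'(z')},\qquad\expect[n']\le Cb^4w,\qquad\expect[w'^2]\ge cb^{-4}w. \]
\end{lemma}
\begin{proof}
Choose $i$ with $|z'-i\ell|\le\ell/2$, and condition on all coefficients except $\xi_i$. Within $A\sigma$ of $z'$ we have $f=G+\sigma\xi_i$, where $G$ is fixed and
\[ G'=F'(z')+O(\sigma^\alpha+\sigma/\ell)=(1+O(\ell))F'(z'). \]
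A grid point $x$ in this neighborhood belongs to $I'$ with probability $|I\cap[G(x),G(x)+\sigma]|/\sigma$. This is at most $|I|/\sigma$. Equality holds on an arc $B$ of length $(1+O(\ell))\sigma/F'(z')$, and the probability is $0$ at distance more than $A\delta$ from $B$.

Multiplying by $|I_x|$ and summing gives $\expect|I'|=(|B|+O(\delta))|I|/\sigma$, which is the first formula. There are at most $Cb^2N\sigma$ grid points within $A\delta$ of $B$, which gives the second. Finally, by the Cauchy--Schwarz inequality,
\[ \expect|I'|^2\ge\frac{|I|}\sigma\sum_{x\in X\cap B}|I_x|^2\ge\frac{|I|}\sigma\cdot\frac{(c\sigma)^2}{Cb^2N\sigma}\ge cb^{-4}\delta|I|. \qedhere \]
\end{proof}

Part (c) of the next lemma is a version of Kolmogorov's estimate for critical branching processes.

\begin{lemma}\label{lem:branching}
Consider the independent tree with root $(z,I)$ of weight $w$, and let $1\le k\le1/\ell$.
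\begin{itemize}
\item[(a)] $\expect[\tilde Z_k]=(1+O(k\ell))\,w\,\cL^k1(z)\le Cw$, and $\mathrm{Var}\,\tilde Z_k\le Ckw$.
\item[(b)] The expected number of grid points in generation $k$ is at most $Cb^4$. A given point of $F^{-k}(z)$ is the position of a node of generation $k$ with probability at most $Cb^4\lambda^{-k}$.
\item[(c)] $\prob[\tilde Z_k>0]\le Cb^{12}w/k$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:onestep}, the expected weight in generation $k$ at $z'\in F^{-k}(z)$ is $(1+O(k\ell))w/(F^k)'(z')$. Summing over $z'$ gives the mean in (a). The same formula for $k-1$, followed by the bound on $\expect[n']$, gives (b).

For the variance, let $D_s$ be the conditional expectation of $\tilde Z_k$ given generations $0,\dots,s$. Given generations $0,\dots,s-1$, it is a sum of independent terms, one for each possible child. The term for a child of weight $w'$ lies between $0$ and $Cw'$, and $w'^2\le Aw'$. Hence $\expect[(D_s-D_{s-1})^2]\le C\expect[\tilde Z_s]\le Cw$. Summing over $s$ completes (a).

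For (c), let $q_k(z,I)=\prob[\tilde Z_k>0]$, and let $a_k$ be the supremum of $q_k(z,I)/(\rho(z)w)$ over all nodes. The sequence $a_k$ is nonincreasing, and $a_1\le Cb^4$ by Lemma~\ref{lem:onestep}. Put $a=a_k$. The branch through $z'\in F^{-1}(z)$ reaches generation $k+1$ with probability at most
\[ p_{z'}=\min\big\{1,\ (1+C\ell)\,aw\rho(z')/F'(z')\big\}, \]
and $p_{z'}\ge cb^{-4}aw$ because $aw\le Cb^4$. The $d\ge2$ branches are independent. From $1-\prod(1-p_i)\le\sum p_i-p_1p_2$ and $\cL\rho=\rho$ we get
\[ q_{k+1}(z,I)\le(1+C\ell)a\rho(z)w-cb^{-8}a^2w^2. \]
Apply this to the children of a node, take expectations using Lemma~\ref{lem:onestep}, and sum over the branches. The result is
\[ a_{k+2}\le(1+C\ell)a_k-cb^{-12}a_k^2. \]
As long as $a_k$ exceeds a large constant times $b^{12}\ell$, this implies $1/a_{k+2}\ge1/a_k+cb^{-12}$. Therefore $a_k\le Cb^{12}\max\{\ell,1/k\}$.
\end{proof}

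\subsection{Comparison of the two trees}
Let $Y\subseteq S^1$ be a set of at most $H$ points. To \emph{freeze} $Y$ means to fix arbitrary values of those $\xi_i$ for which $\psi_i$ is nonzero somewhere on $Y$. The other coefficients remain independent and uniform. The event that an orbit begins with a given sequence of points of $Y$ depends only on the frozen coefficients.

\begin{definition}
A point $y\in X$ is \emph{free from $Y$} if its distance to $F^p(Y\cup\{y\})$ exceeds $\sqrt\ell$ for all $1\le p\le m$.
\end{definition}

The proof of the next lemma is deferred to Appendix~\ref{app:coupling}.

\begin{lemma}\label{lem:coupling}
Freeze a set $Y$ of at most $H$ points. All but at most $N/H$ points of $X$ are free from $Y$. If $y$ is free from $Y$, then its true tree and the independent tree with root $(y,I_y)$ can be coupled to agree up to generation $H$ with probability at least $1-1/H$.
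\end{lemma}

Combining this with Lemma~\ref{lem:branching}(b,c) and Markov's inequality, we see that if $Y$ is frozen and $y$ is free from $Y$, then
\begin{equation}\label{eq:small}
\prob\big[f_X^{-H}(y)=\emptyset\text{ and the basin of $y$ has at most $H^3$ points}\big]\ge1-Cb^{12}/H.
\end{equation}

\begin{proposition}\label{prop:periodic}
With probability at least $1-H^{-1/3}$, the map $f_X$ has at most $NH^{-1/2}$ periodic points.
\end{proposition}
\begin{proof}
A periodic point $y$ has $f_X^{-H}(y)\ne\emptyset$. By Lemma~\ref{lem:coupling} and \eqref{eq:small} with $Y=\emptyset$, the expected number of such points is at most $Cb^{12}N/H$. Apply Markov's inequality.
\end{proof}

\subsection{The basin of the trapped points}
Trapped points are defined by close returns, so \eqref{eq:small} need not apply to them. We apply it instead to suitable points slightly earlier on the orbit.

\begin{proposition}\label{prop:basin}
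With probability at least $1-H^{-1/2}$, at most $H+H^4$ points of $X$ have an orbit which contains a $K$-trapped point.
\end{proposition}
\begin{proof}
Let $Q=\lceil\exp(b^{1/8})\rceil$. By Proposition~\ref{prop:trapped}, the unconditional expected number of $2Q$-trapped points is at most $\exp(Cb^{5/8})\le H^{1/3}$. So, except with probability $H^{-2/3}$, there are at most $H$ of them.

For a $2Q$-trapped point $y$, let $R(y)<2Q+T$ be the first time which completes a run of $T$ consecutive times that are not fresh for $y$. Call $y$ an \emph{entrance} if it is free from $Y=\{y_0,\dots,y_{R(y)}\}$. Given $F$, the fact that $y$ is an entrance can be read from the sequence $y_0,\dots,y_{R(y)}$. We may therefore condition on this sequence, freeze $Y$ and apply \eqref{eq:small}. Averaging over the sequence and over $F$, the expected number of entrances with more than $H^3$ points in their basin is at most $H^{1/3}\cdot Cb^{12}/H$.

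It remains to show that if the orbit of $x$ contains a $K$-trapped point, then $x$ is $2Q$-trapped or lies in the basin of an entrance. Let $t$ be the first time at which $x_t$ is $K$-trapped. If $t<Q$, then $x$ is $2Q$-trapped. Suppose $t\ge Q$. By the minimality of $t$, the points $x_0,\dots,x_t$ are distinct. We claim that some $s\in[t-Q,t)$ satisfies
\begin{equation}\label{eq:entrance}
|x_s-x_{s'}|>2\sqrt\ell\qquad\text{for all }s<s'\le t+2K.
\end{equation}

If not, then every $x_s$ with $t-Q\le s\le t+2K$ is within $2Q\sqrt\ell$ of $S=\{x_t,\dots,x_{t+2K}\}$. Assign to each $s\in[t-Q,t)$ a code which lists, for each multiple $n<T$ of $m$, a point of $S$ within $2Q\sqrt\ell$ of $x_{s+n}$. By Lemma~\ref{lem:separation} with $g=\tilde g=f$ and $\gamma=4Q\sqrt\ell$, points $x_s$ with the same code lie within $C\delta$ of each other. Each code is therefore used at most $Cb^4$ times, and
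\[ Q\le Cb^4(2K+1)^{T/m+1}=\exp\big(O(b^{1/10}\ln b)\big). \]
This is false for large $N$, which proves the claim.

Take $s$ as in \eqref{eq:entrance} and put $y=x_s$. Then $y$ is $2Q$-trapped, and $R(y)\le t-s+K+T$. For $i\le R(y)$ and $1\le p\le m$, the point $F^p(y_i)$ is within $C\Lambda^m\sigma<\sqrt\ell$ of $x_{s+i+p}$, and $s<s+i+p\le t+2K$. By \eqref{eq:entrance}, $y$ is an entrance.
\end{proof}

\section{The distribution at a fixed time}\label{sec:fixed}

The results so far control averages over time. To control $\nu_k$ itself we use \eqref{eq:mass}. Let $\tilde Z_k(y)$ refer to the independent tree with root $(y,I_y)$, and let $\bar\nu_k=\pi_*F^k_*\Leb$. For $k\le H$, Lemma~\ref{lem:branching}(a) and the bounds on $\cL^k1$ give
\begin{equation}\label{eq:mean}
\delta\,\expect[\tilde Z_k(y)]=(1+O(1/H))\,\bar\nu_k(y).
\end{equation}

\begin{lemma}\label{lem:L1}
Freeze a set $Y$ of at most $H$ points. Couple the two trees of each $y\in X$ as in Lemma~\ref{lem:coupling} if $y$ is free from $Y$, and arbitrarily otherwise. Then for $k\le H^{1/10}$,
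\[ \sum_{y\in X}\delta\,\expect|\tilde Z_k(y)-Z_k(y)|\le H^{-1/3}. \]
\end{lemma}
\begin{proof}
We may assume $k\ge1$. Put $D(y)=\tilde Z_k(y)-Z_k(y)$. If $y$ is free from $Y$, then $\expect[D(y)_+]\le(\expect[\tilde Z_k(y)^2]/H)^{1/2}\le C\sqrt{k/H}$. For the at most $N/H$ other points, $\expect[D(y)_+]\le C$. Since $N\delta=b^2$, we get $\sum_y\delta\,\expect[D(y)_+]\le Cb^2\sqrt{k/H}$.

Both $\nu_k$ and $\bar\nu_k$ have total mass $1$, so \eqref{eq:mass} and \eqref{eq:mean} give $\sum_y\delta\,\expect[D(y)]=O(1/H)$. Now use $|D|=2D_+-D$.
\end{proof}

\begin{proposition}\label{prop:short}
With probability at least $1-H^{-1/5}$, we have $W(\nu_k,\mu_f)\le C\theta^k+C/b$ for all $k\le H^{1/10}$.
\end{proposition}
\begin{proof}
Let $\phi$ be a complex function with $|\phi|\le1$, and put $a=\int\phi\,d\bar\nu_k$ and $\Delta=\int\phi\,d\nu_k-a$. By Lemma~\ref{lem:L1} and \eqref{eq:mean}, whenever a set of at most $H$ points is frozen, the conditional expectation of $\Delta$ has modulus at most $2H^{-1/3}$.

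Let $x$ have law $\nu_0$, independently of $f$. The average of $\phi(x_k)-a$ over $x$ is $\Delta$, so
\[ \expect|\Delta|^2=\expect\big[\,\overline{(\phi(x_k)-a)}\,\Delta\big]. \]
Conditioning on $x_0,\dots,x_k$ and freezing these points bounds the right side by $4H^{-1/3}$.

By \eqref{eq:fourier}, $\expect[W(\nu_k,\bar\nu_k)^2]\le CH^{-1/3}$. Hence $W(\nu_k,\bar\nu_k)\le1/b$ for all $k\le H^{1/10}$, except with probability $Cb^2H^{1/10-1/3}\le H^{-1/5}$. Finally $W(\bar\nu_k,\mu_f)\le\delta+C\theta^k+1/b$ by \eqref{eq:gap} and \eqref{eq:scale}.
\end{proof}

The merging of orbits now works in our favor. After many steps the mass sits on points with many preimages, and for such points consecutive generations have nearly equal weight.

\begin{proposition}\label{prop:tv}
With probability at least $1-H^{-1/50}$, we have $\|\nu_k-\nu_{k+1}\|_1\le1/(bK)$ for all $k\ge H^{1/10}$.
\end{proposition}
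\begin{proof}
Let $n=\lfloor H^{1/20}\rfloor$ and $s\in\{\lceil b\rceil,\lceil b\rceil+1\}$. In an independent tree whose root has weight $w$, let $M$ be the sum of $\rho(z')w'$ over the nodes of generation $n$, where $z'$ is the position and $w'$ the weight. Condition on generation $n$. By Lemma~\ref{lem:branching}(a) and \eqref{eq:gap}, $\tilde Z_{n+s}$ has mean $(1+O(\theta^s+s\ell))M$ and variance at most $Cs\tilde Z_n$. By Lemma~\ref{lem:branching}(c),
\[ \expect\big[\tilde Z_n^{1/2}\big]\le\big(\expect[\tilde Z_n]\,\prob[\tilde Z_n>0]\big)^{1/2}\le Cb^6w/\sqrt n. \]
Therefore $\expect|\tilde Z_{n+s}-M|\le Cb^7H^{-1/40}w$ for both values of $s$.

Put $k_0=n+\lceil b\rceil$. The weights of the roots $(y,I_y)$ sum to $1/\delta$. So \eqref{eq:mass} and Lemma~\ref{lem:L1} with $Y=\emptyset$ give
\[ \expect\|\nu_{k_0}-\nu_{k_0+1}\|_1\le Cb^7H^{-1/40}. \]
Markov's inequality yields the required bound at time $k_0<H^{1/10}$. It persists at all later times, because pushing forward by $f_X$ does not increase total variation.
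\end{proof}

\section{Application to Lanford's conjecture}\label{sec:lanford}

We first combine the estimates for a single grid.

\begin{theorem}\label{thm:quant}
Let $f_0$ be an expanding map, and let $J$ be so large that every realization of \eqref{eq:series} is expanding. There are $C,c>0$ and $\theta<1$ such that, for every admissible grid of sufficiently large size $N$, the three conclusions of the Main Theorem hold with probability at least $1-\exp(-c(\ln N)^{2/3})$.
\end{theorem}
\begin{proof}
The realizations of the series form a compact subset of $C^\infty$, so all realizations of $f$ lie in one class $\cE$. With probability at least $1-H^{-1/100}$, the conclusions of Propositions~\ref{prop:equi}, \ref{prop:periodic}, \ref{prop:basin}, \ref{prop:short} and \ref{prop:tv} all hold. Assume that they do. The third conclusion is Proposition~\ref{prop:periodic}.

Let $B$ be the set of points whose orbit contains a $K$-trapped point. It has at most $H+H^4\le\exp(5b^{2/3})$ elements. By Proposition~\ref{prop:equi},
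\begin{equation}\label{eq:allt}
W(\emp_K(x_t),\mu_f)\le Cb^{-1/4}\qquad\text{for all }x\in X\setminus B\text{ and }t\ge0.
\end{equation}
An orbit segment of length $k\ge b^5$ splits into segments of length $K$ and a remainder of relative length $O(1/b)$. This gives the second conclusion. The statement about the periodic orbit follows by letting $k\to\infty$.

For $k\le H^{1/10}$ the first conclusion is Proposition~\ref{prop:short}. For larger $k$, Proposition~\ref{prop:tv} shows that $\nu_k$ is within $1/b$, in total variation, of
\[ \frac1K\sum_{s<K}\nu_{k+s}=\int\emp_K(x_k)\,d\nu_0(x). \]
Since $\nu_0(B)\le\delta|B|\le1/b$, the result follows from \eqref{eq:allt} and the convexity of $W$.
\end{proof}

The lifts of $C^r$ circle maps of degree $d$ form an affine space over $C^r(S^1,\RR)$. Following \cite{HSY}, a Borel subset $S$ of this space is \emph{shy} if there is a random function $g$, with compactly supported law on $C^r(S^1,\RR)$, such that $\prob[f_0+g\in S]=0$ for every $f_0$. A property holds for \emph{almost every} expanding map if, for each $d$, the expanding maps without it form a shy set.

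\begin{proof}[Proof of the Main Theorem]
First let $f$ be as in Theorem~\ref{thm:quant}, and let $\cN$ be the set of $N$ for which the three conclusions hold. The expected proportion of integers in $[2^n,2^{n+1})$ which lie outside $\cN$ is $O(\exp(-cn^{2/3}))$. This is summable in $n$, so the proportions tend to $0$ almost surely, and $\cN$ has density one. For each integer $a\ge2$ the probabilities $\prob[a^n\notin\cN]$ are also summable, so almost surely $\cN$ contains all large powers of $a$.

Now let $S$ be the set of $C^r$ expanding maps of degree $d$ for which the assertion of the Main Theorem fails. It is Borel, since it is described by countably many inequalities involving the maps $f_{X_N}$ and the measure $\mu_f$. Let $g$ be the series in \eqref{eq:series} with $J=3$, and let $f_0$ be any $C^r$ map of degree $d$. Let $A_J$ be the event that the coefficients with $j<J$ make $f_0+g$ expanding, whatever the values of the other coefficients. The tails of the series tend to $0$ in $C^1$, uniformly in the coefficients. So if $f_0+g$ is expanding, then some $A_J$ occurs. Conditioning on the coefficients with $j<J$ and applying the previous paragraph gives $\prob[A_J\text{ and }f_0+g\in S]=0$. Summing over $J$ shows that $S$ is shy.
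\end{proof}

Specializing to the regular grid gives the convergence proposed by Lanford.

\begin{corollary}\label{cor:lanford}
Let $1<r\le\infty$, and let $f_N$ denote $f$ rounded to the nearest multiple of $1/N$. For almost every $C^r$ expanding map $f$ there is a set $\cN$ of density one, containing all large powers of $2$, with the following property. The image of the uniform distribution on $\frac1N\ZZ/\ZZ$ under $f_N^k$ converges weakly to $\mu_f$ whenever $k\to\infty$ and $N\to\infty$ in $\cN$, at arbitrary relative rates.
\end{corollary}

\begin{remark}
We do not prove that $\cN$ contains all large integers, and with $k$ unrestricted we do not expect it to. For a uniformly random self-map of $N$ points, the probability that a fixed point attracts half of the points has order $N^{-1/2}$, which is not summable. The proof also uses bump functions in an essential way. It says nothing about analytic maps or about any individual map, and it does not settle the version of the conjecture in which typical means Baire generic. Finally, the prediction that $f_N$ has about $\sqrt N$ periodic points is not proved here.
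\end{remark}

\appendix

\section{Proof of the coupling lemma}\label{app:coupling}

We work at scale $j_2$. Recall that $\Lambda^m\le\ell^{-1/10}$. For $s\le m$, distinct points of a set $F^{-s}(z)$ are therefore at least $\ell^{1/10}$ apart.

\begin{proof}[Proof of Lemma~\ref{lem:coupling}]
Let $B$ be the set of $z\in S^1$ which lie within $2\sqrt\ell$ of $F^p(Y\cup\{z\})$ for some $1\le p\le m$. The map $z\mapsto F^p(z)-z$ has derivative at least $\lambda-1$ and degree less than $\Lambda^m$. Hence
\[ \Leb(B)\le Cm(H+\Lambda^m)\sqrt\ell\le\ell^{1/3}. \]
If $y\in X$ is not free from $Y$, then $B$ contains the arc of length $1/N$ centered at $y$. No point lies in more than $b^2$ of these arcs, so there are at most $b^2N\ell^{1/3}\le N/H$ such $y$.

Now let $y$ be free from $Y$, and put $\varepsilon=6\Lambda\ell$. We use the same letter for a node and its position. A \emph{clash} is a node within $\varepsilon$ of $F(Y)$, or a pair of distinct nodes within $\varepsilon$ of each other. The children of a node $u$ are determined by the coefficients $\xi_i$ with $i\ell$ within $3\ell$ of $F^{-1}(u)$. So if we explore the true tree breadth first, then until the first clash each node uses only coefficients which are neither frozen nor previously used. The two trees can thus be coupled to agree until the first clash. It suffices to show that generations $0,\dots,H$ of the independent tree contain a clash with probability at most $1/H$.

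By Lemma~\ref{lem:branching}(b), these generations contain at most $Cb^4H$ nodes on average. Except with probability $Cb^4H^{-2}$, they contain at most $H^3$. Suppose a node $u$ of generation $k\le H$ is within $\varepsilon$ of $F(Y)$, or of another node $u'$ of generation $k'\le k$. Let $v$ be the ancestor of $u$ in generation $\max\{k-m,0\}$. There are three cases.

\smallskip\noindent\emph{Case 1: $u$ is within $\varepsilon$ of $F(Y)$.} If $k<m$, then $y=F^k(u)$ is within $\Lambda^m\varepsilon<\sqrt\ell$ of $F^{k+1}(Y)$, which is impossible since $y$ is free. So $u\in F^{-m}(v)$. At most $H$ points of $F^{-m}(v)$ are within $\varepsilon$ of $F(Y)$.

\smallskip\noindent\emph{Case 2: $u'$ lies outside the subtree rooted at $v$.} Then $v$ is not the root, so $u\in F^{-m}(v)$. Condition on the node $v$ and on all nodes of generations $0,\dots,H$ outside its subtree. This does not affect the law of the subtree given $v$. If there are at most $H^3$ outside nodes, then at most $H^3$ points of $F^{-m}(v)$ are within $\varepsilon$ of one of them.

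\smallskip\noindent\emph{Case 3: $u'$ lies in the subtree rooted at $v$.} Put $s=\min\{k,m\}$ and $p=k-k'\le s$. We have $p\ne0$, since distinct points of $F^{-s}(v)$ are more than $\varepsilon$ apart. Applying $F^s$ to $u$ and $u'$ gives\[ |v-F^p(v)|\le\Lambda^m\varepsilon. \]
If the generation of $v$ is less than $m$, this implies $|y-F^p(y)|\le\Lambda^{2m}\varepsilon<\sqrt\ell$, which is impossible since $y$ is free. So $v$ has an ancestor $v^*=F^m(v)$. Let $p'$ be a multiple of $p$ in $[m,2m]$. Iterating the last display gives
\[ |v-F^{p'-m}(v^*)|=|v-F^{p'}(v)|\le2m\Lambda^{3m}\varepsilon<\sqrt\ell. \]
Thus $v$ is one of the at most $m+1$ points of $F^{-m}(v^*)$ which lie within $\sqrt\ell$ of $\{v^*,F(v^*),\dots,F^m(v^*)\}$.

\smallskip
In each case some node has a descendant, $m$ generations below it, at one of a list of positions which is determined without looking at its descendants. By Lemma~\ref{lem:branching}(b), each listed position is occupied with conditional probability at most $Cb^4\lambda^{-m}$. The probability of a clash is therefore at most
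\[ Cb^4H^{-2}+Cb^4H\cdot(H+H^3+m+1)\cdot Cb^4\lambda^{-m}. \]
This is less than $1/H$, because $m\ge cb^{9/10}$ and $\ln H=O(b^{2/3})$.
\end{proof}

\end{document}
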